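\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\ba{{\mathbf a}}\def\bb{{\mathbf b}}\def\bc{{\mathbf c}}\def\bl{{\mathbf l}}
\def\bm{{\mathbf m}}\def\bt{{\mathbf t}}\def\bu{{\mathbf u}}\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}\def\bx{{\mathbf x}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\cG{{\mathcal G}}\def\cL{{\mathcal L}}\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\CC{{\mathbb C}}\def\NN{{\mathbb N}}\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[Weyl's inequality for forms]{Weyl's inequality for forms\\ via degree halving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We estimate exponential sums attached to an arbitrary non-singular form of large degree $d$, saving any prescribed power of the length of summation with a number of variables only quasi-polynomial in $d$. Earlier estimates of this strength need exponentially many variables. In particular, when $\alpha$ is a real algebraic irrational, $\theta\ge 1$ is fixed and $d$ is large, the values of $\alpha F$ on a cube of side $P$ have discrepancy $O(P^{-\theta})$ modulo $1$ for every non-singular integral form $F$ in at least $\exp(C\theta(\log d)^4)$ variables.
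\end{abstract}
\maketitle

\section{Introduction}
There are two classical ways of estimating an exponential sum over a polynomial of degree $d$ in one variable. Weyl's differencing process loses a factor exponential in $d$, while Vinogradov's method \cite{Vin} loses only a factor polynomial in $d$. For general polynomials in many variables the position has been different. There one wants a saving that grows with the number of variables, and since the work of Birch \cite{Bir} such savings have come from repeated differencing, so that about $2^d$ variables are spent on each power of the length that is saved. In this paper we remove the exponential dependence on the degree. Any fixed power can be saved, for a typical frequency, with a number of variables quasi-polynomial in $d$.

We first fix some notation. Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d$, and define its Birch rank by
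$$B(F)=n-\dim\{\bx\in\CC^n:\nabla F(\bx)=\mathbf 0\}.$$
Thus $B(F)=n$ when $F$ is non-singular. For $P\in\NN$ and $f\in\RR[\bx]$, put
$$S(f;P)=\sum_{1\le x_1,\ldots,x_n\le P}e(f(\bx)),$$
where $e(z)=e^{2\pi iz}$. Our principal result, proved in \S7, is the following.

\begin{theorem}\label{t1}
Let $1\le\lambda\le d/20$, and suppose that
\begin{equation}\label{1.1}
B(F)\ge\exp\bigl(512\lambda(\log d)^4\bigr).
\end{equation}
Let $\alpha\in\RR$, $a\in\ZZ$ and $q\in\NN$ satisfy $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$. Then for every $G\in\RR[\bx]$ of degree less than $d$, one has
$$S(\alpha F+G;P)\ll P^n(\log 2P)^n\bigl(q^{-1}+qP^{-d}\bigr)^{\lambda/d}.$$
The implicit constant depends only on $F$ and $\lambda$.
\end{theorem}

When $q$ is near $P^{d/2}$, as may be arranged for most $\alpha$, the saving is about $P^{\lambda/2}$. Since $G$ is arbitrary, the estimate applies equally to every translate of the cube.

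Earlier work falls into two groups. Birch's method gives a bound of the shape
\begin{equation}\label{1.2}
S(\alpha F;P)\ll P^{n+\varepsilon}\bigl(q^{-1}+P^{1-d}+qP^{-d}\bigr)^{B(F)/((d-1)2^{d-1})}
\end{equation}
(see \cite[Lemma 3.3]{BP} for a weighted version). To match Theorem \ref{t1}, this needs a rank of about $\lambda 2^{d-1}$. Browning and Prendiville \cite{BP} supplemented the method with van der Corput differencing. Recently Diao and Wurzinger \cite{DW} introduced a dilated form of that process, and obtained the smooth Hasse principle for $B(F)\ge 2^{d+1}-3$. Their pointwise estimate \cite[Proposition 2.1]{DW} applies within $P^{-d}$ of a fraction whose denominator is $O(P^{j+2})$ and factorises suitably, and it loses a factor $2^j$. For a number such as $\sqrt2$ this forces $j\ge d/2-O(1)$, so that the loss is again exponential.

The second group descends from Vinogradov's method. In one variable, Wooley \cite[Theorem 1.5]{Woo12} obtained the Weyl exponent $1/(2d(d-1))$, and the proof of the main conjecture \cite{BDG,Woo19} improves this to $1/(d(d-1))$. There is a corresponding theory in several variables \cite{ACK,GZ,PPW}. The resulting estimates take no account of the rank of $F$, and the example $F=x_1^d$ shows that no such estimate, uniform in $G$, can save more than $P^{1/2}$.

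As far as we know, therefore, even a saving of a single factor $P$ in $S(\sqrt2F;P)$ has not been available for general non-singular forms in $2^{o(d)}$ variables. In positive characteristic the exponential barrier has been passed by other means. Hase-Liu \cite{HL} proves Birch's theorem with quadratically many variables over function fields with large constant field, using cohomological bounds for complete sums. Chattopadhyay et al.\ \cite{CHLLTV} obtain correlation bounds over fixed finite fields with polynomial dependence on the degree.

We turn to the distribution of polynomials modulo $1$. Write $\|\xi\|$ for the distance from $\xi$ to the nearest integer, and say that $\alpha$ has \emph{type} $\tau$ when $\|h\alpha\|\gg_\alpha h^{-\tau}$ for $h\in\NN$. Almost all real numbers, and by Roth's theorem all real algebraic irrationals, have type $\tau$ for every $\tau>1$.

\begin{theorem}\label{t2}
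Let $\alpha$ have type $\tau\ge1$, let $1\le\theta\le d/(80\tau)$, and suppose that $B(F)\ge\exp(2048\tau\theta(\log d)^4)$. Then, uniformly for $G\in\RR[\bx]$ of degree less than $d$ and for arcs $I\subseteq\RR/\ZZ$, one has
$$\#\{\bx\in\{1,\ldots,P\}^n:\alpha F(\bx)+G(\bx)\in I\}=|I|P^n+O(P^{n-\theta}).$$
In particular, the least value of $\|\alpha F(\bx)+G(\bx)\|$ on this cube is $O(P^{-\theta})$.
\end{theorem}

There is a companion result for very short cubes to an arbitrary modulus.

\begin{theorem}\label{t3}
Let $1\le\theta\le d/40$, and suppose that $B(F)\ge\exp(1024\theta(\log d)^4)$. Let $(a,q)=1$ and $q^{2/d}\le P\le q$, and let $G\in\ZZ[\bx]$ have degree less than $d$. Then for every set $I$ of consecutive residues modulo $q$, one has
$$\#\{\bx\in\{1,\ldots,P\}^n:aF(\bx)+G(\bx)\in I\}=\frac{|I|}{q}P^n+O(P^nq^{-\theta/d}),$$
with an implicit constant depending only on $F$ and $\theta$.
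\end{theorem}

It is right to say what is not achieved. We do not obtain Birch's theorem itself with subexponentially many variables, since a direct application of the circle method would need $\lambda$ to be of order $d$. Nor do we know whether (\ref{1.1}) can be replaced, for fixed $\lambda$, by a bound polynomial in $d$. The constants have not been optimised, and Theorem \ref{t1} improves on (\ref{1.2}) only when $d$ is large.

The argument is outlined in \S2. In \S3 we choose our parameters and prove two combinatorial lemmata. Linear systems are treated in \S4, the degree halving step occupies \S5, and in \S6 this step is iterated. We prove Theorem \ref{t1} in \S7, and deduce Theorems \ref{t2} and \ref{t3} in \S8.

\section{A sketch of the degree halving process}
Write $f=\alpha F+G$. As in Vinogradov's method, we begin by averaging over translations. Taking $r$ directions $\by_1,\ldots,\by_r$, we expand
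$$f(\bx+t_1\by_1+\cdots+t_r\by_r)=\sum_\gamma f_\gamma(\bx)\bt^\gamma,$$
and seek cancellation in the sum over $\bt$ for all but very few $\bx$. The coefficient $f_\gamma$ has degree at most $d-|\gamma|$ in $\bx$. Those of high degree are hard to understand, but they are scarce. When $r$ is small compared with $d$, the monomials of degree below $d/2$ form a proportion of about $2^{-r}$ of the whole.

We therefore make no attempt to control these coefficients, and take a union bound over all their possible values. If the remaining coefficients were uniformly distributed modulo $1$, then the probability of a large sum over $\bt$ would be small enough to absorb this union bound. Playing random top coefficients against arbitrary lower ones in this way is an established device. It was used over finite fields by Ben-Eliezer, Hod and Lovett \cite{BHL}, together with a lower bound for Hilbert functions, and for Weyl sums with generic coefficients by Wooley \cite{Woo16}.

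In our problem the top coefficients are not random. They form a large system of polynomials in $\bx$, of degree at most $d/2$. We need to know only that this system is not too concentrated, outside a small exceptional set. The main point of the paper is that this weak property can itself be proved by the same device. Non-concentration for a system of degree $g$ is reduced to non-concentration for a larger system of degree $g/2$, and the exceptional set grows only by a constant factor. After $O(\log d)$ halvings the system is linear, and can be handled directly provided that its size is less than $B(F)/d$.

A step of Weyl differencing lowers the degree by one and doubles the exponent that must be saved. A step of our process halves the degree and leaves this exponent alone. Its cost is that the size of the system is multiplied by $\exp(O(\lambda(\log d)^3))$.

\section{Preliminary estimates}
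Until the end of \S7 we assume the hypotheses of Theorem \ref{t1}, so that $d\ge20$, and we write $B=B(F)$ and $f=\alpha F+G$. Implicit constants may depend on $F$ and $\lambda$, and on a parameter $K$ where one occurs. They never depend on $\alpha$, $q$, $G$ or $P$. We write $|\bx|$ for the maximum norm of a vector, $|\gamma|$ for the sum of the entries of a multi-index, and $[T]=\{1,\ldots,T\}$. We put $\TT=\RR/\ZZ$, and use $\mu$ for the Haar probability measure on any power of $\TT$.

Put
$$k=\lceil12\lambda\rceil,\qquad J=\lfloor\log_2d\rfloor,\qquad \delta_j=d^{-(J+4-j)(k+2)}\quad(0\le j\le J),$$
and
$$M=\delta_0^{-1},\qquad L=M^{3(J+2)}.$$
Then $12\le k\le d$, $k+2\le15\lambda$ and $J\ge4$. Hence (\ref{1.1}) gives
\begin{equation}\label{3.1}
dL^{J+1}=d^{1+3(J+1)(J+2)(J+4)(k+2)}\le d^{170\lambda J^3}\le B.
\end{equation}

Next put
$$H=\min\{q,P^d/q\},\qquad T=\lfloor H^{1/(3d)}\rfloor.$$
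Theorem \ref{t1} is trivial when $T<2$, so we suppose that $T\ge2$, and we put $\ell=\lfloor P/T\rfloor$. Since $(2T)^d\le T^{3d}\le P^d/q$, we have
\begin{equation}\label{3.2}
T^{3d}\le q\le\ell^d\quad\text{and}\quad \ell T\le P.
\end{equation}
Moreover $T^{-k/4}\ll H^{-\lambda/d}$. It therefore suffices to prove that
\begin{equation}\label{3.3}
S(f;P)\ll P^n(\log2P)^nT^{-k/4}.
\end{equation}

For a vector $\bt$, let $\bm_D(\bt)=(\bt^\gamma)_{|\gamma|=D}$ be the vector of its monomials of degree $D$. Our first lemma is a crude form of known lower bounds for the Hilbert function of a subset of a grid (see \cite{GGHNY,NW}). We include the short proof.

\begin{lemma}\label{l3.1}
Let $D\ge1$ and $r\ge k$, and put $C_0=\binom rkD^k$. If $V$ is a real linear space of dimension less than $\binom{D+r-k}{D}$, then
$$\#\{\bt\in[T]^r:\bm_D(\bt)\in V\}\le C_0T^{r-k}.$$
\end{lemma}

\begin{proof}
Let $A$ be the set in question. Order monomials by degree and then lexicographically. Call $\gamma$ \emph{new} if $\bt^\gamma$, as a function on $A$, is not a linear combination of earlier monomials. The new monomials form a basis of $\RR^A$, so there are $|A|$ of them. If $\gamma$ is not new, then neither is any $\gamma+\gamma'$, as one sees on multiplying a relation by $\bt^{\gamma'}$. Also $t_i^T$ is not new, since $\prod_{j=1}^T(t_i-j)$ vanishes on $A$. Thus the new exponents form a downward closed subset of $\{0,\ldots,T-1\}^r$.

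At most $C_0T^{r-k}$ points of the latter set have $k$ or more coordinates smaller than $D$. If $|A|>C_0T^{r-k}$, then some new exponent has at least $r-k+1$ coordinates no smaller than $D$. All $\binom{D+r-k}{D}$ monomials of degree $D$ in $r-k+1$ of the corresponding variables are then new, and hence linearly independent on $A$. This contradicts the bound on $\dim V$.
\end{proof}

The second lemma fixes the number of directions to be used at each step.

\begin{lemma}\label{l3.2}
Let $1\le D<d$. There is an integer $r\ge2k$ such that $(1+r/D)^D\le eM^2$, and such that the numbers
$$N=\binom{D+r}{r}\quad\text{and}\quad N_0=\binom{\lfloor D/2\rfloor+r}{r}$$
satisfy $MN_0\le N\le L$.
\end{lemma}

\begin{proof}
Let $r$ be the least natural number for which $Z=(1+r/D)^D$ is at least $M^2$. Increasing $r$ by one multiplies $Z$ by at most $e$, so $Z\le eM^2\le M^3$. Since $Z\le e^r$ and $M\ge e^k$, we have $r\ge2k$. Also
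$$\frac N{N_0}=\prod_{D/2<j\le D}\frac{r+j}{j}\ge Z^{1/2}\ge M.$$

The binomial theorem gives $N\le Z(1+D/r)^r$. When $r\le D$ one has $Z\ge2^r$ and $(1+D/r)^r\le d^r$. When $r>D$ one has $Z\ge2^D$ and $(1+D/r)^r\le e^D\le d^D$. In both cases $N\le Z^{1+\log_2d}\le M^{3(J+2)}$.
\end{proof}

\section{The auxiliary linear systems}
We use $2n$ directions, of the shape
$$\by_i=\ba_i+\ell\bb_i\quad(1\le i\le2n),$$
where $\ba_i,\bb_i\in\ZZ^n$ will depend only on $F$. For multi-indices $\beta$ with $2n$ entries, define polynomials $f_\beta$ by
$$f\Bigl(\bx+\sum_it_i\by_i\Bigr)=\sum_\beta f_\beta(\bx)\bt^\beta.$$
We call $d-|\beta|$ the \emph{level} of $\beta$. The degree of $f_\beta$ is at most the level of $\beta$. A \emph{system} is a set $\cS$ of multi-indices of positive level, and its level is the largest level of its members. We write $f_\cS(\bx)$ for the point $(f_\beta(\bx))_{\beta\in\cS}$ of $\TT^\cS$.

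When $\kappa\in\NN$, a \emph{$\kappa$-cell} is a product of intervals $[jT^{-\kappa},(j+1)T^{-\kappa})$ with $j\in\ZZ$. We say that $\cS$ is \emph{$(\kappa,\Lambda)$-flat} if, for each $K\ge1$ and each union $E\subseteq\TT^\cS$ of $\kappa$-cells, one has
\begin{equation}\label{4.1}
\#\{\bx\in\ZZ^n:|\bx|\le KP,\ f_\cS(\bx)\in E\}\ll P^n\bigl(T^{-k}+T^\Lambda\mu(E)\bigr),
\end{equation}
with an implicit constant independent of $E$. The empty system is $(\kappa,0)$-flat.

To choose the directions, treat $X$ as an indeterminate, and define vectors $\bw_{\beta,j}$, depending polynomially on $(\ba,\bb)$, by
\begin{equation}\label{4.2}
\nabla F\Bigl(\sum_it_i(\ba_i+X\bb_i)\Bigr)=\sum_{|\beta|=d-1}\sum_{j=0}^{d-1}\bw_{\beta,j}\bt^\beta X^j.
\end{equation}
The next lemma is the only place where the singular locus of $F$ enters. The device of intersecting with a diagonal subspace goes back to Birch \cite{Bir}.

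\begin{lemma}\label{l4.1}
There exist $\ba_i,\bb_i\in\ZZ^n$ $(1\le i\le2n)$ with the following property. For every system $\cS$ of level $1$ with $d|\cS|\le B$, the vectors $\bw_{\beta,j}$ $(\beta\in\cS,\ 0\le j<d)$ are linearly independent.
\end{lemma}

\begin{proof}
There are finitely many systems, and integer points are Zariski dense. It therefore suffices to show, for each $\cS$, that independence fails only on a proper subvariety of the space $\CC^m$ of pairs $(\ba,\bb)$, where $m=4n^2$.

Fix a non-zero complex vector $\bc=(c_{\beta,j})$, and let $Z_\bc\subseteq\CC^m$ be the cone defined by $\sum c_{\beta,j}\bw_{\beta,j}=\mathbf 0$. On substituting $\ba_i=\sigma_i\bz$ and $\bb_i=\eta\sigma_i\bz$ in (\ref{4.2}), this equation becomes
$$\Bigl(\sum_{\beta,j}c_{\beta,j}\frac{(d-1)!}{\beta!}\binom{d-1}{j}\sigma^\beta\eta^j\Bigr)\nabla F(\bz)=\mathbf 0.$$
Choose $\sigma$ and $\eta$ so that the scalar factor is non-zero. As $\bz$ varies we obtain an $n$-dimensional linear subspace of $\CC^m$ which meets $Z_\bc$ in dimension $n-B$. Every irreducible component of $Z_\bc$ contains the origin, so the affine dimension theorem gives $\dim Z_\bc\le m-B$. Since $\bc$ varies in a projective space of dimension $d|\cS|-1<B$, the union of the cones $Z_\bc$ has dimension less than $m$.
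\end{proof}

We fix such vectors from now on. By (\ref{3.2}), one has $|\sum t_i\by_i|\ll P$ whenever $|\bt|\le T$.

\begin{lemma}\label{l4.2}
Let $\cS$ be a system of level $1$ with $d|\cS|\le B$, and let $\kappa\le3d$. Then $\cS$ is $(\kappa,0)$-flat.
\end{lemma}

\begin{proof}
Since $\deg G<d$, for $\beta\in\cS$ we have
$$f_\beta(\bx)=f_\beta(\mathbf 0)+\alpha\sum_{j=0}^{d-1}\ell^j\,\bw_{\beta,j}\cdot\bx.$$
By Lemma \ref{l4.1}, there are a natural number $\Delta\ll1$ and integer vectors $\bz_{\beta,j}$ of size $O(1)$ such that $\bw_{\beta',j'}\cdot\bz_{\beta,j}$ equals $\Delta$ when $(\beta',j')=(\beta,j)$, and vanishes otherwise. Hence
$$f_\beta\Bigl(\bx+\sum_{\beta',j}u_{\beta',j}\bz_{\beta',j}\Bigr)=f_\beta(\bx)+\alpha\Delta\sum_{j=0}^{d-1}u_{\beta,j}\ell^j.$$
Let the $u_{\beta,j}$ be independent and uniform on $\{0,\ldots,\ell-1\}$. The sums on the right are then independent and uniform on $\{0,\ldots,\ell^d-1\}$.

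As $v$ runs over $q$ consecutive integers, the points $\alpha v$ lie within $1/q$ of distinct members of a coset of $q^{-1}\ZZ/\ZZ$. By (\ref{3.2}), the number of $v$ with $0\le v<\Delta\ell^d$ for which $\alpha v$ lies in a given arc of length $T^{-\kappa}$ is therefore
$$\ll(\ell^d/q+1)(qT^{-\kappa}+1)\ll\ell^dT^{-\kappa}.$$
Thus, for each $\bx$ and each union $E$ of $\kappa$-cells, the probability that $f_\cS$ sends the shifted point into $E$ is $O(\mu(E))$. The shifts have size $O(P)$. Summing over $|\bx|\le K'P$, with $K'=K+O(1)$ suitably large, we find that the left hand side of (\ref{4.1}) is $O(P^n\mu(E))$.
\end{proof}

\section{The degree halving step}
Let $\cS$ be a system of level $g\ge2$ with $R\le B/d$ members. Put $D=g-1$, and take $r$, $N$ and $N_0$ from Lemma \ref{l3.2}. The members of $\cS$ together involve fewer than $n$ of the $2n$ directions, and $r<N\le L\le n$. We may therefore select $r$ directions that are not involved. For $\bt\in\ZZ^r$, write $Y\bt$ for the corresponding linear combination of these directions, and let $\gamma$ run over the multi-indices supported on them.

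For $\beta\in\cS$, the supports of $\beta$ and $\gamma$ are disjoint. Hence the multi-indices $\beta+\gamma$ are distinct, and
$$f_\beta(\bx+Y\bt)=\sum_\gamma f_{\beta+\gamma}(\bx)\bt^\gamma.$$
Let $\cS'$ consist of those $\beta+\gamma$ whose level lies in $[1,g/2]$, and let $\cL$ consist of those whose level exceeds $g/2$. In the first case $|\gamma|\le D$, and in the second $|\gamma|\le\lfloor D/2\rfloor$. Thus
\begin{equation}\label{5.1}
|\cS'|\le RN\quad\text{and}\quad|\cL|\le RN_0.
\end{equation}

The polynomials $f_{\beta+\gamma}$ of level $0$ are constants. For $\bc\in\TT^{\cS'}$ and $\bl\in\TT^\cL$, define $\Phi(\bt;\bc,\bl)\in\TT^\cS$ by
$$\Phi_\beta(\bt;\bc,\bl)=\sum_{\gamma:\,\beta+\gamma\in\cS'}c_{\beta+\gamma}\bt^\gamma+\sum_{\gamma:\,\beta+\gamma\in\cL}l_{\beta+\gamma}\bt^\gamma+\sum_{\gamma:\,|\beta+\gamma|=d}f_{\beta+\gamma}\bt^\gamma.$$
Then
\begin{equation}\label{5.2}
f_\cS(\bx+Y\bt)=\Phi(\bt;f_{\cS'}(\bx),f_\cL(\bx)).
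\end{equation}
Finally, let $\cU$ be the set of members of $\cS$ of level $g$, and put $\cV=\cS\setminus\cU$.

\begin{lemma}\label{l5.1}
Suppose that $\cV$ is $(\kappa,\Lambda_1)$-flat and that $\cS'$ is $(\kappa+g,\Lambda_2)$-flat. Put
$$s=\binom{D+r-k}{D}\quad\text{and}\quad\Lambda=k+\frac{\Lambda_2+(\kappa+g)RN_0+k}{s}.$$
Then $\cS$ is $(\kappa,\Lambda_1+\Lambda)$-flat.
\end{lemma}

\begin{proof}
Let $E\subseteq\TT^\cU\times\TT^\cV$ be a union of $\kappa$-cells, and consider its fibres over $\TT^\cV$. Let $E_1$ be the union of the fibres of measure exceeding $T^{-\Lambda}$, and put $E_2=E\setminus E_1$. The projection of $E_1$ to $\TT^\cV$ is a union of $\kappa$-cells of measure at most $T^\Lambda\mu(E)$. By the flatness of $\cV$, the contribution of $E_1$ to the left hand side of (\ref{4.1}) is
$$\ll P^n\bigl(T^{-k}+T^{\Lambda_1+\Lambda}\mu(E)\bigr).$$
It remains to show that $E_2$ contributes $O(P^nT^{-k})$.

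With $C_0$ as in Lemma \ref{l3.1}, call $\bx$ \emph{bad} if $f_\cS(\bx+Y\bt)\in E_2$ for more than $2C_0T^{r-k}$ points $\bt\in[T]^r$. For a suitable $K'=K+O(1)$, averaging over translations shows that the contribution of $E_2$ is at most
$$T^{-r}\sum_{|\bx|\le K'P}\#\{\bt\in[T]^r:f_\cS(\bx+Y\bt)\in E_2\}.$$
It is therefore enough to prove that the number of bad $\bx$ with $|\bx|\le K'P$ is $O(P^nT^{-k})$.

We first discretise the coefficients indexed by $\cL$. Let $E^+$ be the set of points within distance $NT^{-\kappa}$ of $E_2$, in the maximum norm. Since $E_2$ is a union of $\kappa$-cells and $N\ll1$, every fibre of $E^+$ over $\TT^\cV$ has measure $O(T^{-\Lambda})$. Let $\cG$ be the set of points of $\TT^\cL$ whose coordinates are multiples of $T^{-\kappa-g}$. For $\bl\in\cG$, let $\Omega_\bl$ be the set of $\bc\in\TT^{\cS'}$ such that $\Phi(\bt;\bc,\bl)\in E^+$ for more than $2C_0T^{r-k}$ points $\bt\in[T]^r$.

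Altering each coordinate of $\bc$ and $\bl$ by at most $T^{-\kappa-g}$ moves $\Phi(\bt;\bc,\bl)$ by at most $NT^{-\kappa}$. So by (\ref{5.2}), if $\bx$ is bad then the whole $(\kappa+g)$-cell containing $f_{\cS'}(\bx)$ lies in some $\Omega_\bl$. Let $E'$ be the union of all such cells.

We next estimate $\mu(\Omega_\bl)$. Call an $s$-tuple $(\bt_1,\ldots,\bt_s)$ of points of $[T]^r$ \emph{independent} if $\bm_D(\bt_1),\ldots,\bm_D(\bt_s)$ are linearly independent. Suppose that $\bc\in\Omega_\bl$. Choosing the points one at a time, and applying Lemma \ref{l3.1} at each stage, we find at least $T^{(r-k)s}$ independent tuples with
\begin{equation}\label{5.3}
\Phi(\bt_i;\bc,\bl)\in E^+\quad(1\le i\le s).
\end{equation}

Conversely, fix an independent tuple. Freeze all coordinates of $\bc$ except the $c_{\beta+\gamma}$ with $\beta\in\cU$ and $|\gamma|=D$. These multi-indices have level $1$, and so do belong to $\cS'$. The values $\Phi_\beta(\bt_i;\bc,\bl)$ with $\beta\in\cV$ are now fixed. An integer matrix with linearly independent rows induces a surjective homomorphism of tori, which preserves Haar measure. Hence the $s$ points $(\Phi_\beta(\bt_i;\bc,\bl))_{\beta\in\cU}$ are independent and uniform on $\TT^\cU$. The set of $\bc$ satisfying (\ref{5.3}) consequently has measure $O(T^{-\Lambda s})$.

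There are at most $T^{rs}$ tuples in all, and so
$$\mu(\Omega_\bl)\,T^{(r-k)s}\ll T^{rs}\,T^{-\Lambda s}.$$
Summing over $\bl\in\cG$ and recalling (\ref{5.1}), we obtain
$$\mu(E')\ll T^{(\kappa+g)RN_0-(\Lambda-k)s}=T^{-\Lambda_2-k}.$$
The flatness of $\cS'$ now shows that there are $O(P^nT^{-k})$ bad $\bx$ with $|\bx|\le K'P$, as required.
\end{proof}

\section{The iteration}
In Lemma \ref{l5.1} the loss $\Lambda_2$ is divided by $s$, which is nearly as large as the factor $N$ by which the system has grown. The loss per polynomial therefore increases only moderately at each halving, and the numbers $\delta_j$ have been chosen to accommodate this.

\begin{lemma}\label{l6.1}
Let $0\le j\le J$ and $1\le g<2^{j+1}$, with $g\le d$, and let $\kappa\in\NN$ satisfy $\kappa+2g\le3d$. Let $\cS$ be a system of level at most $g$ having $R\le L^{J+1-j}$ members. Then $\cS$ is $(\kappa,g(\delta_jR+2k))$-flat.
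\end{lemma}

\begin{proof}
By (\ref{3.1}) we have $dR\le B$. We use induction on $g$, for all $j$ and $\kappa$ simultaneously. The case $g=1$ is Lemma \ref{l4.2}. Suppose then that $g\ge2$, so that $j\ge1$. We may assume that $\cS$ has level exactly $g$, and we adopt the notation of \S5 and Lemma \ref{l5.1}.

By the inductive hypothesis, $\cV$ is $(\kappa,\Lambda_1)$-flat with
$$\Lambda_1=(g-1)(\delta_jR+2k).$$
The system $\cS'$ has level at most $h=\lfloor g/2\rfloor<2^j$, and has at most $RN\le L^{J+2-j}$ members. Moreover $(\kappa+g)+2h\le3d$. The inductive hypothesis, with $j-1$ in place of $j$, shows that $\cS'$ is $(\kappa+g,\Lambda_2)$-flat with
$$\Lambda_2=d(\delta_{j-1}RN+2k).$$

Now
\begin{equation}\label{6.1}
\frac Ns=\prod_{i=r-k+1}^r\frac{D+i}{i}\le d^k.
\end{equation}
Since $\delta_{j-1}=d^{-k-2}\delta_j$ and $M^{-1}\le\delta_{j-1}$, Lemma \ref{l3.2} gives
$$1\le N_0\le\delta_{j-1}N\le d^{-2}\delta_js.$$
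In particular $s\ge d^2$. The number $\Lambda$ of Lemma \ref{l5.1} therefore satisfies
$$\Lambda\le k+\frac{\delta_jR}{d}+\frac{3\delta_jR}{d}+\frac{(2d+1)k}{s}\le\delta_jR+2k.$$
Thus $\Lambda_1+\Lambda\le g(\delta_jR+2k)$, and Lemma \ref{l5.1} completes the induction.
\end{proof}

\section{The estimate of Weyl type}
We now apply the construction of \S5 to the system $\cS=\{0\}$, which represents $f$ itself and has level $g=d$. Thus $D=d-1$, the function $\Phi$ takes values in $\TT$, and
$$\cS'=\{\gamma:1\le d-|\gamma|\le d/2\}.$$
Define
$$A(\bc,\bl)=T^{-r}\sum_{\bt\in[T]^r}e(\Phi(\bt;\bc,\bl)).$$
In this section we put
$$s=\binom{D-1+r-2k}{D-1}.$$
The only mean value estimate that we need is the following elementary one.

\begin{lemma}\label{l7.1}
Uniformly in $\bl$, one has
$$\int_{\TT^{\cS'}}|A(\bc,\bl)|^{2s}\,{\rm d}\bc\ll T^{-ks}.$$
\end{lemma}

\begin{proof}
Let $\bt_1,\ldots,\bt_{2s}$ be independent and uniform on $[T]^r$. By orthogonality, the integral is at most the probability that
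$$\sum_{i=1}^{2s}(-1)^i\bt_i^\gamma=0\quad(\gamma\in\cS').$$
Write $\bt_i=(\bu_i,\bv_i)$ with $\bu_i\in[T]^k$ and $\bv_i\in[T]^{r-k}$. Every $\gamma$ with $|\gamma|=D$ lies in $\cS'$, so these equations include
\begin{equation}\label{7.1}
\sum_{i=1}^{2s}(-1)^iu_{ij}\bm_{D-1}(\bv_i)=\mathbf 0\quad(1\le j\le k).
\end{equation}

If the vectors $\bm_{D-1}(\bv_i)$ have rank at least $s$, then for each $j$ the system (\ref{7.1}) imposes at least $s$ independent linear conditions on $u_{1j},\ldots,u_{2s,j}$. Given such $\bv_i$, the probability of (\ref{7.1}) is at most $T^{-ks}$.

If the rank is less than $s$, then there are $s$ indices $i$ for which $\bm_{D-1}(\bv_i)$ lies in the span of its predecessors, this span having dimension less than $s$. Apply Lemma \ref{l3.1} with $r-k$ and $D-1$ in place of $r$ and $D$. For each $i$, the event just described has probability $O(T^{-k})$, conditionally on $\bv_1,\ldots,\bv_{i-1}$. Summing over the $O(1)$ choices of the indices, we see that the rank is less than $s$ with probability $O(T^{-ks})$.
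\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
We first compare $s$ with $N$. Since $d\ge20$ we have $2J+9\le D$, and so Lemma \ref{l3.2} gives
$$1+r/D\le(eM^2)^{1/D}\le d^{k+2}.$$
Estimating a ratio of binomial coefficients as in (\ref{6.1}), we find that
$$N=\Bigl(1+\frac rD\Bigr)\binom{D-1+r}{D-1}\le d^{3k+2}s.$$
As $M^{-1}\le\delta_J=d^{-4k-8}$, it follows that
$$1\le N_0\le\delta_JN\le d^{-6}s.$$

Apply Lemma \ref{l6.1} to $\cS'$, with $j=J$, $g=\lfloor d/2\rfloor$ and $\kappa=2d$. This is legitimate because $|\cS'|\le N\le L$. We find that $\cS'$ is $(2d,\Lambda)$-flat with $\Lambda=d(\delta_JN+2k)$. The preceding inequalities, together with $k\le d$, give
\begin{equation}\label{7.2}
\Lambda+2dN_0+k\le3d^{-5}s+3d^2\le s\le ks/2.
\end{equation}

Let $\cG$ now be the set of points of $\TT^\cL$ whose coordinates are multiples of $T^{-2d}$. Let $E$ be the union of those $2d$-cells of $\TT^{\cS'}$ that are contained in
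$$\bigcup_{\bl\in\cG}\{\bc:|A(\bc,\bl)|>T^{-k/4}\}.$$
Lemma \ref{l7.1} and Markov's inequality show that $\mu(E)\ll T^{2dN_0-ks/2}$. By (\ref{7.2}) and the flatness of $\cS'$, for each $K$ we obtain
\begin{equation}\label{7.3}
\#\{|\bx|\le KP:f_{\cS'}(\bx)\in E\}\ll P^nT^{-k}.
\end{equation}

If $f_{\cS'}(\bx)\notin E$, then its cell contains a point $\bc$ with $|A(\bc,\bl)|\le T^{-k/4}$ for every $\bl\in\cG$. Altering each coordinate of $\bc$ and $\bl$ by at most $T^{-2d}$ changes $A(\bc,\bl)$ by $O(T^{-d})$. Hence $A(f_{\cS'}(\bx),f_\cL(\bx))\ll T^{-k/4}$ for such $\bx$. In view of (\ref{5.2}) and (\ref{7.3}), we conclude that
\begin{equation}\label{7.4}
\sum_{|\bx|\le KP}\Bigl|T^{-r}\sum_{\bt\in[T]^r}e(f(\bx+Y\bt))\Bigr|\ll P^nT^{-k/4}.
\end{equation}

It remains to deal with the boundary of the cube. The indicator function of $[P]^n$ on $\ZZ^n$ is
$$\chi(\bz)=\int_{\TT^n}\Psi(\xi)e(\xi\cdot\bz)\,{\rm d}\xi,\qquad\text{where}\quad\Psi(\xi)=\sum_{\bv\in[P]^n}e(-\xi\cdot\bv),$$
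and $\int|\Psi|\ll(\log2P)^n$. For a suitable $K\ll1$ we have the exact identity
$$S(f;P)=\sum_{|\bx|\le KP}T^{-r}\sum_{\bt\in[T]^r}\chi(\bx+Y\bt)e(f(\bx+Y\bt)).$$
Insert the integral for $\chi$. The estimate (\ref{7.4}) is uniform in $G$, and so holds also with $f(\bz)+\xi\cdot\bz$ in place of $f(\bz)$. This gives (\ref{3.3}), and with it the theorem.
\end{proof}

\section{Distribution modulo one, and modulo $q$}
Both applications follow from the Erd\H os--Tur\'an inequality (see \cite[Chapter 1]{Mon}). In our setting it states that for every real polynomial $f$, every arc $I\subseteq\TT$ and every $U\ge1$,
\begin{equation}\label{8.1}
\#\{\bx\in[P]^n:f(\bx)\in I\}-|I|P^n\ll\frac{P^n}U+\sum_{1\le h\le U}\frac{|S(hf;P)|}h.
\end{equation}

\begin{proof}[The proof of Theorem \ref{t2}]
Here implicit constants may also depend on $\alpha$ and $\tau$. Take $f=\alpha F+G$ and $U=P^\theta$. For $1\le h\le U$, Dirichlet's theorem supplies coprime integers $a$ and $q$ with $1\le q\le P^{d/2}$ and $|qh\alpha-a|\le P^{-d/2}$. Then $|h\alpha-a/q|\le q^{-2}$. Since $\alpha$ has type $\tau$, we have $(qh)^{-\tau}\ll P^{-d/2}$, whence
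$$q\gg P^{d/(2\tau)-\theta}\ge P^{d/(3\tau)}.$$
Thus $q^{-1}+qP^{-d}\ll P^{-d/(3\tau)}$. Theorem \ref{t1}, with $\lambda=4\tau\theta$, gives
$$S(hf;P)\ll P^{n-4\theta/3}(\log2P)^n,$$
and the first assertion follows from (\ref{8.1}). For the second, take $I$ to be an arc about $0$ whose length is a large multiple of $P^{-\theta}$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t3}]
Take $f=(aF+G)/q$ and $U=q^{\theta/d}$. For $1\le h\le U$, the denominator $q'$ of $ha/q$ in lowest terms satisfies $q^{3/4}\le q'\le q$. Since $P^d\ge q^2$, we have $1/q'+q'P^{-d}\ll q^{-3/4}$. Theorem \ref{t1}, with $\lambda=2\theta$, gives
$$S(hf;P)\ll P^n(\log2q)^nq^{-3\theta/(2d)}.$$
A set $I$ of consecutive residues corresponds to a half-open arc of length $|I|/q$, and so the conclusion again follows from (\ref{8.1}).
\end{proof}

\end{document}
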